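\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\err}{err}

\title{On the depth of shuffle-based sorting networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a shuffle-based sorting network, consecutive stages of comparators are always connected by the same wiring, the perfect shuffle.
Batcher's bitonic sorter is such a network, of depth $O(\log^2 n)$, and Plaxton and Suel proved that depth $\Omega(\log^2 n/\log\log n)$ is necessary.

We prove that there are shuffle-based sorting networks of depth $O(\log^2 n/\log\log n)$.
The optimal depth is therefore $\Theta(\log^2 n/\log\log n)$, which settles the asymptotic form of a question of Knuth.
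The proof projects a butterfly of comparators on its two halves, and shows that its output has few alternations whatever the input.
\end{abstract}

\section{Introduction}

A sorting network sorts by a sequence of compare-exchange operations that is fixed in advance. Ajtai, Koml\'os, and Szemer\'edi~\cite{AKS83} showed that $O(\log n)$ parallel steps suffice, if the wiring may change freely from one step to the next. At the other extreme lie the networks that use a single wiring throughout, the {\em perfect shuffle}. In 1971, Stone~\cite{S71} observed that the bitonic sorter of Batcher~\cite{B68} can be laid out in this way, with depth $O(\log^2 n)$.

Knuth~\cite[Section 5.3.4, Exercise 47]{K98} asked how far this depth can be reduced. Plaxton and Suel~\cite{PS94} proved a lower bound of $\Omega(\log^2 n/\log\log n)$. To our knowledge, neither bound has since been improved asymptotically, which leaves the following question: Is the bitonic sorter optimal among shuffle-based networks, up to a constant factor?

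We show that it is not, and that the lower bound is tight.

Our proof bears some resemblance to the argument of Cardinal, Langerman, and P\'erez-Lantero~\cite{CLP18} on tree associahedra. They project a sequence of local operations on the two halves of a complete binary tree, treat the projections by induction, and count {\em alternations}, which bit-reversal permutations keep numerous at every level. Our count goes in the opposite direction. Projecting a butterfly of comparators on its halves shows that it always destroys most alternations. Its possible outputs are then close to a small family, and one fixed permutation makes the whole family behave like random inputs. Bit reversal is what lets the shuffle realize that permutation.

Section~\ref{sec:def} describes the model and reduces it to a more convenient one. Section~\ref{sec:statement} recalls the known bounds and states our theorem, which is proved in Section~\ref{sec:proof}.

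\section{Definitions}
\label{sec:def}

\subsection{Shuffle-based networks}

Logarithms are in base two. There are $n=2^k$ registers, numbered from $0$ to $n-1$, each holding one key. Bit $0$ of an integer is its least significant bit. We use the model of Plaxton and Suel~\cite{PS94}.

\begin{definition}
A {\em stage} first moves the key of each register $b_{k-1}b_{k-2}\cdots b_0$, written in binary, to register $b_{k-2}\cdots b_0b_{k-1}$. It then applies to each pair of registers $2i,2i+1$ one of four operations, chosen in advance: put the smaller key first, put the larger key first, exchange the keys, or do nothing. A {\em shuffle-based network} is a sequence of stages, and its {\em depth} is their number.
\end{definition}

Let $D(n)$ be the smallest depth of a shuffle-based network that sorts all inputs.

A {\em pass} consists of $k$ consecutive stages. Since $k$ shuffles compose to the identity, a pass can be described without them. For $i=k-1,\ldots,0$, in this order, it applies one of the four operations to each pair of registers that differ only in bit $i$. We call this a {\em step in direction $i$}.

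\subsection{Related structures}

Passes have been studied from several sides, and we borrow from each.

In switching theory, a pass without comparisons is known as an omega network. Parker~\cite{P80} proved that three such passes realize every permutation.

In parallel computing, one often allows the inverse shuffle as well. Leighton and Plaxton~\cite{LP98} then achieve depth $2^{O(\sqrt{\log\log n})}\log n$. Their construction goes back and forth within small subcubes, whereas a shuffle-based network needs $k$ stages to return to a direction. We take two ideas from their work: a butterfly of comparators approximately ranks a random input, and a union bound extends this to any small family of inputs.

In coding theory, the recursion that governs a butterfly on random bits describes the polarization of erasure channels~\cite{A09}. The potential function in Lemma~\ref{lem:proj} is standard there.

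In the analysis of Boolean functions, the numbers of alternations used below are, up to scaling, the influences. It is classical that monotone functions have small total influence and hence short approximate descriptions~\cite{BT96}. We also cover a set by the neighborhood of a small fingerprint, in the manner of Kleitman and Winston~\cite{KW82}.

\subsection{Butterflies and rounds}

A {\em cube} of dimension $j$ is a list of $2^j$ distinct registers, indexed from $0$ to $2^j-1$. The {\em butterfly} $B_j$ acts on a cube as follows. For $i=j-1,\ldots,0$, and for every index $x$ whose bit $i$ is zero, it compares the keys at $x$ and $x+2^i$ and puts the smaller one at $x$. A {\em partial butterfly} omits some of these comparators.

\begin{definition}
A {\em round} is either a fixed permutation of the registers, or the simultaneous application of partial butterflies to disjoint cubes of a common dimension.
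\end{definition}

From now on, a {\em network} is a sequence of rounds. Running copies of a network on disjoint sets of registers does not increase the number of rounds. The next lemma follows from Parker's result, but a short proof is available.

\begin{lemma}
\label{lem:sim}
A round on $n=2^k$ registers can be carried out in at most nine passes.
\end{lemma}
\begin{proof}
Let $\rho$ be the bit-reversal permutation, which swaps bits $i$ and $i'=k-1-i$ for every $i>i'$. Such a swap is the result of three additions modulo two: add bit $i'$ to bit $i$, add bit $i$ to bit $i'$, and again add bit $i'$ to bit $i$. Each addition is a step made of exchanges. The first two additions of all swaps fit in one pass, and the third ones fit in another.

By the theorem of Bene\v{s}~\cite{B65}, every permutation is realized by exchange steps in directions $k-1,\ldots,0$, followed by exchange steps in directions $0,\ldots,k-1$. The second half is a pass conjugated by $\rho$. Given a permutation $\pi$, we can thus write $\rho\pi=(\rho P_2\rho)P_1$ with passes $P_1,P_2$. Hence $\pi=P_2\rho P_1$ takes four passes.

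For a round of partial butterflies of dimension $j$, move each cube to a block of the form $[a2^j,(a+1)2^j)$. Perform the comparisons in one pass, and move the cubes back.
\end{proof}

\section{Depth of shuffle-based sorting networks}
\label{sec:statement}

The classical upper bound is immediate in this language. We will need it for small groups of registers.

\begin{lemma}[Batcher~\cite{B68}]
\label{lem:batcher}
There is a network with $2j$ rounds that sorts $2^j$ registers.
\end{lemma}
\begin{proof}
Batcher showed that the butterfly sorts any list that first increases and then decreases. For $i=1,\ldots,j$, cut the registers into consecutive blocks of size $2^i$. Reverse the second half of each block, and apply $B_i$ to the block.
\end{proof}

With Lemma~\ref{lem:sim}, this gives $D(n)=O(\log^2 n)$. Plaxton and Suel~\cite{PS94} proved that $D(n)=\Omega(\log^2 n/\log\log n)$. We supply the matching upper bound.

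\begin{theorem}
\label{thm:main}
The minimum depth of a shuffle-based sorting network on $n=2^k$ registers is
\[
D(n)=\Theta\left(\frac{\log^2 n}{\log\log n}\right).
\]
\end{theorem}

Our networks are deterministic and sort every input. Some of their permutations are obtained by the probabilistic method, and we make no attempt to optimize constants.

\section{Proof}
\label{sec:proof}

\subsection{Preliminaries}

By the zero-one principle~\cite{K98}, it suffices to sort strings of zeros and ones, which we call {\em patterns}. We write $u(x)$ for the entry of a pattern $u$ in register $x$, and $|u-v|$ for the Hamming distance between two patterns. The sorted patterns of length $m$ are $s_\tau=0^\tau1^{m-\tau}$, for $0\le\tau\le m$. Define
\[
\err(u)=\min_\tau |u-s_\tau|.
\]

Turning one input of a comparator from $0$ to $1$ turns exactly one output from $0$ to $1$. Therefore every network $M$ preserves the entrywise order of patterns, and satisfies
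\begin{equation}
\label{eq:lip}
|M(u)-M(v)|\le|u-v|.
\end{equation}
Applying this to a sorting network, we see that $u$ is within distance $2\err(u)$ of its sorted rearrangement.

A network is {\em standard} if it has no permutation round, and each comparator puts the smaller key in the register with the smaller number. A standard network fixes every $s_\tau$, so it does not increase the distance to $s_\tau$. It also preserves any prefix of zeros and any suffix of ones.

We use the bounded differences inequality~\cite{M89}: if a function $g$ of $m$ independent bits changes by at most one when a bit is changed, then $\Pr[g\ge \mathbb{E}g+\Delta]\le\exp(-2\Delta^2/m)$ for all $\Delta\ge0$.

A pattern $v$ of length $2^j$ is {\em monotone} if $v(x)\le v(x+2^i)$ whenever $i<j$ and bit $i$ of $x$ is zero. Let $\varphi(p)=\sqrt{p(1-p)}$. The first part of the next lemma is an instance of an observation of Gale and Karp~\cite{GK72}.

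\begin{lemma}[Projection Lemma]
\label{lem:proj}
The butterfly $B_j$, applied to $2^j$ registers in their natural order, has the following properties.
\begin{enumerate}
\item Its output is always monotone.
\item There are increasing bijections $f_x:[0,1]\to[0,1]$ such that, if the inputs are independent and equal to $1$ with probability $p$, then output $x$ equals $1$ with probability $f_x(p)$. Moreover, $\sum_x\varphi(f_x(p))\le 3^{j/2}\varphi(p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. The first step of $B_j$ compares the two halves $u_0,u_1$ of the input. The other comparators stay within a half, and their projection on either half is $B_{j-1}$. The two halves of the output are thus
\[
B_{j-1}(u_0\wedge u_1)\quad\text{and}\quad B_{j-1}(u_0\vee u_1).
\]
Both are monotone by induction. The first is entrywise at most the second, since networks preserve that order. This proves (1).

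In the setting of (2), the entries of $u_0\wedge u_1$ are independent with mean $p^2$, and those of $u_0\vee u_1$ are independent with mean $2p-p^2$. Both maps are increasing bijections of $[0,1]$. By the Cauchy--Schwarz inequality,
\[
\varphi(p^2)+\varphi(2p-p^2)=\varphi(p)\left(\sqrt{p(1+p)}+\sqrt{(1-p)(2-p)}\right)\le\sqrt3\,\varphi(p),
\]
and (2) follows.
\end{proof}

A single misplaced entry can be repaired in a constant number of rounds, however far it has to travel.

\begin{lemma}
\label{lem:lone}
There is a standard network with four rounds on $m=2^j$ registers that sorts every pattern $u$ with $\err(u)\le1$.
\end{lemma}
\begin{proof}
Let $B=B_j$. Give register $x$ the index $y=x+1 \bmod m$, and let $B^+$ be the butterfly on this cube without the comparators touching index $0$. Let $B^-$ be the mirror image of $B^+$, which uses the indices $x-1\bmod m$ and omits the comparators touching index $m-1$. All three are standard. We apply $B,B^+,B,B^-$, in this order.

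Suppose that $u$ is $s_\tau$ with an extra one in a register $x<\tau$. A standard comparator preserves this form. It moves the extra one exactly when it compares $x$ with a register strictly between $x$ and $\tau$.

Let $x$ be the position of the extra one after $B$. If $x=m-1$, the pattern is sorted. Otherwise, let $i$ be the lowest zero bit of $x$. Monotonicity gives $x+2^i\ge\tau$. So $y=x+1$ is a multiple of $2^i$ with $y\le\tau<y+2^i$, that is, $y$ is obtained from $\tau$ by clearing its $i$ lowest bits. In $B^+$, the steps in directions at least $i$ do not move the extra one. The remaining steps restore the bits of $\tau$, from the highest to the lowest. The extra one ends at index $\tau$, which is register $\tau-1$. The pattern is now sorted, and remains so.

If $u$ is $s_\tau$ with an extra zero, it still has this form after $B,B^+$. Since $B$ is its own mirror image, the symmetric argument shows that $B,B^-$ sort it.
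\end{proof}

To repair many entries at once, we project the pattern on subsets of the registers. Let $N\le n/4$ be a power of two. The {\em rows} are the intervals $[aN,(a+1)N)$, numbered by $a\geq 0$. A {\em column system} is a partition of the registers into $N$ {\em columns}, each with one register in every row. The associated {\em column network} applies Lemma~\ref{lem:lone} to every column, listed in increasing order. It is standard and has four rounds.

A pattern is {\em confined} if there is a window of at most three consecutive rows such that all entries before it are zeros and all entries after it are ones.

\begin{lemma}
\label{lem:columns}
If a pattern differs from $s_\tau$ in at most one register of each column, then the column network makes it confined.
\end{lemma}
\begin{proof}
Let $a=\lfloor\tau/N\rfloor$. In $s_\tau$, each column is sorted and has $a$ or $a+1$ zeros. In the given pattern, each column has between $a-1$ and $a+2$ zeros, and the network sorts it. Afterwards, the rows before $a-1$ contain only zeros, and the rows after $a+1$ only ones.
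\end{proof}

Given a network $M$ on $4N$ registers, define a network $M^*$ on $n$ registers in two phases. The first applies $M$ to every group of rows $4a,\ldots,4a+3$. The second applies $M$ to every complete group of rows $4a+2,\ldots,4a+5$.

\begin{lemma}
\label{lem:groups}
Suppose that the output of $M$ is always within distance $\eta$ of the sorted rearrangement of its input. Then $\err(M^*(w))\le4\eta$ for every confined pattern $w$.
\end{lemma}
\begin{proof}
First replace $M$ by an exact sorter. The pattern then stays confined to the same window. This window lies in a single group of one of the two phases, so the result is sorted.

In each phase of this exact process, at most two groups are not constant, and $M$ leaves constant groups unchanged. Using $M$ in that phase thus alters its output in at most $2\eta$ registers. The bound follows from~\eqref{eq:lip}.
\end{proof}

\subsection{Approximate sorting}

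We first show that a constant number of rounds sort every pattern up to a polylogarithmic factor. In this subsection, inequalities are asserted for all sufficiently large $j$.

\begin{lemma}
\label{lem:approx}
For all sufficiently large $j$, there is a network $A_j$ with $O(1)$ rounds on $m=2^j$ registers such that $\err(A_j(u))\le m/j^{80}$ for every pattern $u$.
\end{lemma}
\begin{proof}
Let $t=\lfloor j^{1/10}\rfloor$. Let $\mathcal F$ be the family of patterns $w$ for which there are $t$ bits of $x$ on which $w(x)$ does not depend. There are at most $2^j=m$ ways to choose these bits, so
\[
|\mathcal F|\le m\,2^{m/2^t}.
\]

\begin{claim}[Alternations]
\label{cl:alt}
For every pattern $u$, the pattern $B_j(u)$ is within distance $j^{-1/4}\err(u)+m2^{-t}$ of a member of $\mathcal F$.
\end{claim}
\begin{proof}
Let $e=\err(u)$ and $v=B_j(u)$. Then $v$ is monotone, and $|v-s_\tau|\le e$ for some $\tau$. An {\em alternation in direction $i$} is a pair of registers that differ only in bit $i$ and have different entries in $v$. Let $a_i$ be their number.

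Let $\chi_i(x)$ be $1$ if bit $i$ of $x$ is one, and $-1$ otherwise. Monotonicity gives $a_i=\sum_x v(x)\chi_i(x)$. With $h=\lfloor j/2\rfloor$ and $W=\sum_{i<h}\chi_i$, we obtain
\[
\sum_{i<h}a_i=\sum_x s_\tau(x)W(x)+\sum_x\bigl(v(x)-s_\tau(x)\bigr)W(x).
\]
The function $W$ sums to zero on each block $[a2^h,(a+1)2^h)$, and $s_\tau$ is constant on all of these blocks except possibly one. The first sum on the right is therefore at most $h\sqrt m$.

By the bounded differences inequality applied to $\pm W/2$, at most $2m\exp(-j^{1/5})$ registers satisfy $|W(x)|>j^{3/5}$. The second sum is therefore at most $j^{3/5}e+2hm\exp(-j^{1/5})$.

Let $T$ consist of the $t$ directions $i<h$ with the fewest alternations. Then
\[
\sum_{i\in T}a_i\le\frac{t\,j^{3/5}}{h}\,e+t\left(\sqrt m+2m\exp(-j^{1/5})\right)\le j^{-1/4}e+m2^{-t}.
\]

For $z\in\{0,1\}^T$, let $v_z(x)$ be the entry of $v$ in the register obtained from $x$ by overwriting the bits in $T$ with $z$. Then $v_z\in\mathcal F$. Choose $x$ and $z$ independently and uniformly, and overwrite the bits one at a time. Each intermediate register is uniform, so overwriting bit $i$ changes the entry with probability $a_i/m$. Hence some $z$ satisfies $|v-v_z|\le\sum_{i\in T}a_i$.
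\end{proof}

\begin{claim}[Ranking]
\label{cl:rank}
There are permutations $\pi_1,\pi_2$ of the registers such that every $w\in\mathcal F$ satisfies $\err(\pi_2B_j\pi_1(w))\le 3^{j/2}+m2^{-t/3}$.
\end{claim}
\begin{proof}
With the functions of the Projection Lemma, let $\theta_x=f_x^{-1}(1/2)$. Let $\pi_2$ arrange the outputs by nonincreasing $\theta_x$. For every $p$, the pattern that has a one at $x$ exactly when $\theta_x<p$ is sorted by $\pi_2$.

Let $u$ have independent entries with mean $p$. Output $x$ of $B_j(u)$ differs from the above pattern with probability $\min\{f_x(p),1-f_x(p)\}\le\varphi(f_x(p))$. So the expectation of $\err(\pi_2B_j(u))$ is at most $3^{j/2}$. By~\eqref{eq:lip} and the bounded differences inequality, this quantity exceeds $3^{j/2}+m2^{-t/3}$ with probability at most $\exp(-2m2^{-2t/3})$.

Now fix $w\in\mathcal F$, with $pm$ ones, and choose $\pi_1$ uniformly at random. Then $\pi_1(w)$ is distributed as $u$ conditioned on having exactly $pm$ ones. This is the most likely number of ones, so it has probability at least $1/(m+1)$. The probability that $\pi_1$ fails for some member of $\mathcal F$ is thus at most
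\[
m\,2^{m/2^t}\cdot(m+1)\exp\left(-2m2^{-2t/3}\right)<1.\qedhere
\]
\end{proof}

Consider the four-round network $C=\pi_2B_j\pi_1B_j$. Claims~\ref{cl:alt} and~\ref{cl:rank}, together with~\eqref{eq:lip}, give
\[
\err(C(u))\le j^{-1/4}\err(u)+m2^{-t}+3^{j/2}+m2^{-t/3}\le j^{-1/4}\err(u)+m2^{-t/4}.
\]
Let $A_j$ consist of $321$ repetitions of $C$. Since $\err(u)\le m$, its output satisfies
\[
\err(A_j(u))\le mj^{-321/4}+2m2^{-t/4}\le m/j^{80}.\qedhere
\]
\end{proof}

\subsection{Upper bound}

The guarantee of Lemma~\ref{lem:approx} is relative to the number of registers. To use it repeatedly, we gather almost all remaining errors in a window not much longer than their number.

\begin{lemma}
\label{lem:main}
There is a network with $O(k/\log k)$ rounds that sorts $n=2^k$ registers.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:batcher}, we may assume that $k$ is sufficiently large.

Fix $\tau$. The {\em errors} of a pattern are the registers in which it differs from $s_\tau$. Partition each of the intervals $[0,\tau)$ and $[\tau,n)$ into maximal blocks of the form $[a2^b,(a+1)2^b)$. There are at most $2k$ blocks in total.

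Let $x$ lie in a block of size $2^b$. Among its $b$ lowest bits, call {\em free} the zeros if $x<\tau$, and the ones if $x\ge\tau$. The {\em slack} of $x$ is its number of free bits. Within a block, a register is determined by its set of free bits. Hence for every $r\ge0$,
\begin{equation}
\label{eq:slack}
\text{at most $2k(k+1)^r$ registers have slack at most $r$.}
\end{equation}
For a set $F$ of registers, let $K(F)$ be the set of registers that differ from some member of $F$ in at most $20$ bits.

\begin{claim}[Clustering]
\label{cl:cluster}
Let $v$ be a monotone pattern with at most $e$ errors, where $e\ge1$.
\begin{enumerate}
\item Every error has slack at most $\log e$.
\item There is a set $F$ with $|F|\le e/k^3$ such that $K(F)$ contains all errors of slack greater than $k^{1/3}$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $x$ be an error. Changing any subset of its free bits gives a register in the same block, which is also an error by monotonicity. This proves (1).

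Among the errors of slack greater than $k^{1/3}$, choose a maximal set $F$ whose members pairwise differ in more than $20$ bits. By maximality, $K(F)$ contains all these errors. From each $x\in F$, changing ten free bits produces at least $(k^{1/3}/10)^{10}\ge k^3$ errors. Different members of $F$ produce disjoint sets of errors, so $|F|\le e/k^3$.
\end{proof}

\begin{claim}[Reduction]
\label{cl:reduce}
Let $2^{\sqrt k}\le e\le n/k^{80}$. There is a network with $O(1)$ rounds that maps every pattern $u$ with $\err(u)\le e$ to a pattern $u'$ with $\err(u')\le e/\sqrt k$.
\end{claim}
\begin{proof}
Let $N$ be the power of two with $ek^{38}\le N<2ek^{38}$, so that $4N\le n$. Choose a column system at random, by assigning the registers of each row to the columns with an independent uniform bijection.

Fix a set $F$ with $|F|\le e/k^3$, and let $K=K(F)$. Then $|K|\le(k+1)^{20}|F|\le ek^{18}\le N/2$. Reveal the columns of the members of $K$ one at a time, and call a member a {\em collision} if its column contains an earlier member. Given the past, this happens with probability at most $|K|/(N-|K|)\le2|K|/N$. The probability of at least $q=\lceil e/k\rceil$ collisions is thus at most
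\[
\binom{|K|}{q}\left(\frac{2|K|}{N}\right)^q\le\left(\frac{6|K|^2}{qN}\right)^q\le\left(\frac6k\right)^q\le2^{-e/k}.
\]
There are at most $(n+1)^{e/k^3}\le2^{2e/k^2}$ choices of $F$. We can therefore fix a column system in which every such $K(F)$ has at most $e/k$ collisions.

Let $j=\log(4N)$, so that $j\ge\sqrt k$. Our network applies $B_k$ to all registers, then the column network, and then $A_j^*$.

Suppose that $|u-s_\tau|\le e$. The pattern $v=B_k(u)$ is monotone and has at most $e$ errors. Let $F$ be given by Claim~\ref{cl:cluster}. Obtain $v'$ from $v$ by correcting the errors that have slack at most $k^{1/3}$ or are collisions of $K(F)$. By~\eqref{eq:slack},
\[
|v-v'|\le2k(k+1)^{k^{1/3}}+e/k\le2e/k.
\]
The pattern $v'$ has at most one error in each column, so by Lemma~\ref{lem:columns} the column network makes it confined. By Lemma~\ref{lem:approx}, the network $A_j$ satisfies the hypothesis of Lemma~\ref{lem:groups} with
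\[
\eta=2\cdot4N/j^{80}\le 8N/k^{40}\le16e/k^2.
\]
Using~\eqref{eq:lip} to pass from $v'$ back to $v$, we conclude that
\[
\err(u')\le 2e/k+64e/k^2\le e/\sqrt k.\qedhere
\]
\end{proof}

\begin{claim}[Completion]
\label{cl:finish}
There is a network with $O(\sqrt k\log k)$ rounds that sorts every pattern $u$ with $\err(u)\le2^{\sqrt k}$.
\end{claim}
\begin{proof}
Let $X_\tau$ be the set of registers whose slack with respect to $\tau$ is at most $\sqrt k$. By~\eqref{eq:slack}, its size is at most $Q=2k(k+1)^{\sqrt k}$. Let $N$ be the smallest power of two with $N\ge2^{\sqrt k}Q^2$. Then $\log N=O(\sqrt k\log k)$, and in particular $4N\le n$.

In a random column system, two given registers share a column with probability at most $1/N$. So with probability at least $1-2^{-\sqrt k}$, the system {\em separates} $X_\tau$, meaning that each column contains at most one of its members. Take $\lceil\sqrt k\rceil+1$ independent systems. The probability that for some $\tau$ none of them separates $X_\tau$ is at most $(n+1)2^{-k-\sqrt k}<1$. Fix the systems so that this does not happen.

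For each system in turn, apply $B_k$ and then the column network. Finally apply $M^*$, where $M$ is the sorter of Lemma~\ref{lem:batcher} on $4N$ registers. This takes $O(\sqrt k+\log N)$ rounds.

Suppose that $|u-s_\tau|\le2^{\sqrt k}$. Everything before $M^*$ is standard, so the number of errors does not grow during that part. Consider a system that separates $X_\tau$. Just before its column network, the pattern is monotone, and by Claim~\ref{cl:cluster} all its errors lie in $X_\tau$. By Lemma~\ref{lem:columns}, this column network makes the pattern confined. The later standard rounds keep it confined, and $M^*$ sorts it by Lemma~\ref{lem:groups} with $\eta=0$.
\end{proof}

We now assemble the network. First apply $A_k$, after which every pattern has $\err\le e$ with $e=n/k^{80}$. As long as $e>2^{\sqrt k}$, apply Claim~\ref{cl:reduce} and divide $e$ by $\sqrt k$. This happens at most $2k/\log k$ times, and the successive values of $e$ do not depend on the input. Then apply Claim~\ref{cl:finish}. All patterns are now sorted, and the total number of rounds is
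\[
O(1)+O(k/\log k)+O(\sqrt k\log k)=O(k/\log k).\qedhere
\]
\end{proof}

By Lemma~\ref{lem:sim}, each round costs at most $9k$ stages. Lemma~\ref{lem:main} therefore gives $D(n)=O(k^2/\log k)$. Since $k=\log n$, this matches the lower bound of Plaxton and Suel and proves Theorem~\ref{thm:main}.

\end{document}
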